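\documentclass[10pt]{amsart}

\usepackage{microtype}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[The zero-point energy of the Wigner crystal]{The zero-point energy of the Wigner crystal\\in $2$, $8$, and $24$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the low-density expansion that Wigner's theory predicts for the ground state of the two-dimensional electron gas: the energy per particle is the electrostatic energy of the triangular lattice plus the zero-point energy of its phonons, up to an error $o(r_s^{-3/2})$. The thermodynamic limit is taken first, and no crystalline order is assumed. We obtain the same expansion for Riesz interactions in $\R^8$ and $\R^{24}$, and we extend it to magnetic fields and dipolar gases. The planar results use the sharp linear programming bounds recently constructed for the triangular lattice.
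\end{abstract}

\maketitle

\section{Introduction}

The electron gas, or jellium, consists of identical quantum particles that repel one another and move in a uniform background of opposite charge. At low density the repulsion dominates the kinetic energy, and Wigner \cite{Wigner1934,Wigner1938} predicted that the particles then make small oscillations around the points of a lattice. This picture gives a two-term formula for the ground state energy, namely the electrostatic energy of the lattice followed by the zero-point energy of its vibrations \cite{CHM,Carr}. For electrons confined to a plane, Bonsall and Maradudin \cite{BM} obtained
\begin{equation}\label{eq:BM}
-\frac{1.106103}{r_s}+\frac{0.814}{r_s^{3/2}}
\end{equation}
hartrees per particle, where $\pi r_s^2$ is the area per particle in atomic units and the coefficients are rounded.

This formula is a standard benchmark for numerical work \cite{DN}, but its derivation presupposes the crystal. In this paper, we derive it from the many-body Schr\"odinger operator. The proof also applies in eight and twenty-four dimensions.

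Let $d\in\{2,8,24\}$, and let $\Lambda$ be the triangular, $E_8$, or Leech lattice, respectively, scaled to have covolume~$1$. Let $v(x)=|x|^{-s}$ with $d-2<s<d$. We place $N$ particles in the cube $Q=[0,L]^d$ with $L^d=N$. For an even function $p$ and a configuration $X=(x_1,\dots,x_N)$, set $U_p(X)=\sum_{i<j}p(x_i-x_j)$ and
\[
V_p(X)=U_p(X)-\sum_{i=1}^N\int_Q p(x_i-y)\,dy+\frac12\int_Q\int_Q p(x-y)\,dx\,dy.
\]
The ground state energy is
\[
E_N(\hbar)=\inf_\Psi\int_{Q^N}\left(\frac{\hbar^2}{2}|\nabla\Psi|^2+V_v|\Psi|^2\right)dX,
\]
where $\Psi$ is smooth, has compact support in the interior of $Q^N$, and has $L^2$ norm~$1$. The particles may be fermions, bosons, or distinguishable, with any finite number of spin states. Our results are the same in all these cases.

Let $\Lambda^*$ be the dual lattice, and let $\T=\R^d/\Lambda^*$, which has volume~$1$. The \emph{dynamical matrix} of $p$ is
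\[
D_p(\xi)=\sum_{x\in\Lambda\setminus\{0\}}\big(1-\cos 2\pi\langle x,\xi\rangle\big)\nabla^2p(x),
\]
where $\nabla^2$ denotes the Hessian. For $p=v$ this sum converges absolutely, and we will see that it is positive semidefinite. The square roots of its eigenvalues are the phonon frequencies. Define
\[
e_0=\frac12\zeta_\Lambda(s)\quad\text{and}\quad e_1=\frac12\int_\T\tr\sqrt{D_v(\xi)}\,d\xi,
\]
where $\zeta_\Lambda(s)$ is the analytic continuation of $\sum_{x\in\Lambda\setminus\{0\}}|x|^{-s}$.

Our main theorem says that these constants give the first two terms of the energy:

\begin{theorem}\label{theorem:main}
Let $d\in\{2,8,24\}$ and $d-2<s<d$. Then
\[
\lim_{\hbar\to0+}\ \limsup_{N\to\infty}\ \frac1\hbar\left|\frac{E_N(\hbar)}{N}-e_0-\hbar e_1\right|=0.
\]
\end{theorem}

The planar electron gas is the case $d=2$ and $s=1$. Rescaling a gas of density $\rho=1/(\pi r_s^2)$ to density~$1$ turns its energy into $\rho^{1/2}E_N(\rho^{1/4})$. Its energy per particle is therefore
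\[
\frac{e_0}{\pi^{1/2}\,r_s}+\frac{e_1}{\pi^{3/4}\,r_s^{3/2}}+o\big(r_s^{-3/2}\big)
\]
as $r_s\to\infty$, and these are the coefficients evaluated in \eqref{eq:BM}.

The first term comes from classical crystallization. Petrache and Serfaty \cite{PS} showed that the classical minimality of $\Lambda$ follows from universal optimality in the sense of Cohn and Kumar \cite{CK}. Universal optimality is a theorem of Cohn, Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV} for $d=8$ and $d=24$, and two recent preprints of OpenAI \cite{OpenAI1,OpenAI2} establish it for $d=2$. Our planar results depend on those preprints, through Theorem~\ref{theorem:input} alone. Classical uniqueness in the plane has since been studied by Faulhuber and Petersen \cite{FP}, and Muratov and Simon \cite{MS} have announced uniqueness and rigidity theorems for $s=1$ on tori. For the passage from quantum to classical energies at leading order, see \cite{LLS} and the survey \cite{Lewin}.

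To our knowledge, the second term has not previously been justified in any dimension $d\ge2$. The harmonic approximation is well understood for a fixed number of particles \cite{Simon,CDS}, and uniformly in the number of variables for certain convex wells \cite{Sjostrand}. These results do not apply here. The energy allows a number of defects of order $\hbar N$, so the particles need not be close to any single copy of $\Lambda$, and there is no displacement field in which to expand. In addition, the lowest phonon frequencies tend to zero as $N\to\infty$.

We get around these obstacles using an idea of Cohen, Cohn, and Viazovska \cite{CCV}. They formulated linear programming bounds for stationary point processes, and they deduced from the equality conditions that an optimal process must be a random copy of $E_8$ or the Leech lattice. Weak limits of bounded-energy states belong to their class of processes, so this form of uniqueness determines the limiting spectrum of the Hessian in a low-energy state. We combine it with a step of Newton's method. The step cannot take the classical energy below its minimum, and this fact yields a sharp quadratic lower bound in terms of the forces on the particles. Unlike displacements, forces make sense in the presence of defects.

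The proof also shows that low-energy states resemble $\Lambda$ in most windows of any fixed size as $\hbar\to0$. It does not establish long-range order at fixed $\hbar$, and it does not treat $d=3$, where even the classical problem is open.

Section~\ref{section:background} collects what we need about the classical energy, and Section~\ref{section:proof} proves Theorem~\ref{theorem:main}. Section~\ref{section:extensions} adapts the argument to magnetic fields and to exponents $s>d$.

\section{Gaussian energies and point processes}
\label{section:background}

We normalize the Fourier transform by $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}\,dx$, and we write $|\Omega|$ for the volume of a set $\Omega$. Let $G_t(x)=e^{-\pi t|x|^2}$, whose integral is $t^{-d/2}$, and let $u_p=\frac12\sum_{x\in\Lambda\setminus\{0\}}p(x)$. As in \cite{PS}, we decompose $v$ into Gaussians:
\[
v=\int_0^\infty G_t\,d\mu(t),\quad\text{where}\quad d\mu(t)=\frac{\pi^{s/2}}{\Gamma(s/2)}\,t^{s/2-1}\,dt.
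\]
Then $V_v=\int V_{G_t}\,d\mu(t)$, by Tonelli's theorem applied to each term. The usual Mellin transform formula for $\zeta_\Lambda$ in the range $0<s<d$ reads
\begin{equation}\label{eq:mellin}
e_0=\int_0^\infty\Big(u_{G_t}-\tfrac12t^{-d/2}\Big)\,d\mu(t).
\end{equation}

We will use the following sharp auxiliary functions. They are constructed in \cite[Lemma~6.2]{CKMRV} for $d\in\{8,24\}$ and in \cite{OpenAI1,OpenAI2} for $d=2$.

\begin{theorem}\label{theorem:input}
For each $t>0$, there is an even, real-valued Schwartz function $f$ on $\R^d$ such that $f\le G_t$ and $\widehat f\ge0$ everywhere, $f=G_t$ on $\Lambda\setminus\{0\}$, and $\widehat f=0$ on $\Lambda^*\setminus\{0\}$.
\end{theorem}

Poisson summation shows that $\widehat f(0)-f(0)=2u_{G_t}$.

Call a point process $\eta$ on $\R^d$ \emph{admissible} if it is stationary, has intensity~$1$, and satisfies $\E[\eta(\Omega)^2]<\infty$ for bounded Borel sets $\Omega$. We allow multiple points. If $x_1,x_2,\dots$ are the particles of $\eta$, then its reduced second factorial moment measure $\alpha$ is defined by
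\[
\E\sum_{i\ne j}\varphi(x_i)p(x_j-x_i)=\int\varphi(x)\,dx\int p\,d\alpha
\]
for nonnegative Borel functions $\varphi$ and $p$. By \cite[Section~2]{CCV}, a ball of radius $r\ge1$ has $\alpha$-measure $O(r^d)$, and the Fourier transform $S$ of $\delta_0+\alpha-1$ is a positive measure. With $f$ as in Theorem~\ref{theorem:input}, we therefore have the linear programming bound
\begin{equation}\label{eq:LP}
\int G_t\,d\alpha-2u_{G_t}=\int(G_t-f)\,d\alpha+\int\widehat f\,dS\ge0
\end{equation}
of \cite[Theorem~4.2]{CCV}.

One consequence is that $D_{G_t}(\xi)$ is positive semidefinite. Indeed, if $\xi$ is a rational multiple of a vector in $\Lambda^*$ and $a\in\R^d$, then the points $x+\varepsilon a\cos2\pi\langle x,\xi\rangle$ with $x\in\Lambda$ form a periodic configuration, and a uniformly random translate of it is admissible. The left side of \eqref{eq:LP} for this process vanishes at $\varepsilon=0$, and its second derivative there is a positive multiple of $\langle a,D_{G_t}(\xi)a\rangle$. Continuity handles the remaining $\xi$.

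From now on, $I$ is a compact interval of positive length in $(0,\infty)$, and
\[
w=\int_I G_t\,d\mu(t).
\]
The function $w$ is smooth and positive, and all its derivatives have Gaussian decay. Because $\int|\nabla^2G_t(x)|\,d\mu(t)=O(|x|^{-s-2})$ is summable over $\Lambda\setminus\{0\}$, the matrices $D_w$ converge uniformly to $D_v$ as $I$ increases to $(0,\infty)$. Both $D_w$ and $D_v$ are positive semidefinite.

\begin{proposition}\label{prop:unique}
If $\eta$ is admissible and $\int w\,d\alpha\le2u_w$, then $\eta$ is almost surely an isometric copy of $\Lambda$.
\end{proposition}

\begin{proof}
The left side of \eqref{eq:LP} is a nonnegative, real analytic function of $t>0$, and its integral over $I$ with respect to $\mu$ is at most zero. It therefore vanishes identically. By uniqueness of Laplace transforms, $\alpha$ and $\sum_{x\in\Lambda\setminus\{0\}}\delta_x$ have the same image under $x\mapsto|x|^2$.

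For $d\in\{8,24\}$, Lemma~3.3 of \cite{CCV} states that an isometry-invariant admissible process is a uniformly random isometric copy of $\Lambda$ if $\alpha$ is supported on the spheres about the origin through the nonzero points of $\Lambda$. We apply it to the image of $\eta$ under an independent, uniformly random element of $O(d)$.

For $d=2$, let $r$ be the minimal distance of $\Lambda$. The measure $\alpha$ vanishes on the open disk of radius $r$ about the origin and has mass $6$ on its boundary. Thus the particles are almost surely $r$-separated, so that each has at most six neighbors at distance $r$. The mean number of such neighbors is six, and hence almost surely every particle is surrounded by a regular hexagon of them. Passing from neighbor to neighbor, we find a copy of $\Lambda$ in every nonempty sample, and there is no room for further particles. The intensity of $\eta$ then equals the probability that it is nonempty, so that probability is~$1$.
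\end{proof}

The next lemma lets us discard both the background and the Gaussians outside $I$. We write $Q_r=[-r,L+r]^d$.

\begin{lemma}\label{lemma:reduction}
There are numbers $\gamma_N\ge0$, depending on $I$ and tending to zero, such that the function
\[
W(X)=U_w(X)-Nu_w+\gamma_NN
\]
satisfies $W\ge0$ on $(Q_1)^N$ and $V_v\ge Ne_0+W-2\gamma_NN$ on $Q^N$.
\end{lemma}

\begin{proof}
Fix $t$, let $f$ be as in Theorem~\ref{theorem:input}, and set $Q'=Q_{\sqrt L}$. Testing the positive definite function $f$ against $\sum_i\delta_{x_i}-1_{Q'}$ gives
\[
\sum_{i,j}f(x_i-x_j)\ge2\sum_i\int_{Q'}f(x_i-y)\,dy-\int_{Q'}\int_{Q'}f(x-y)\,dx\,dy=N\widehat f(0)+o(N),
\]
uniformly for $X\in(Q_1)^N$. Since $f\le G_t$, it follows that
\begin{equation}\label{eq:finiteLP}
\liminf_{N\to\infty}\frac1N\min_{(Q_1)^N}U_{G_t}\ge u_{G_t}.
\end{equation}
Fatou's lemma now shows that $U_w\ge Nu_w-o(N)$ uniformly on $(Q_1)^N$.

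Next, we have
\begin{equation}\label{eq:background}
V_{G_t}\ge U_{G_t}-Nt^{-d/2}+\frac12\int_Q\int_QG_t(x-y)\,dx\,dy,
\end{equation}
and the double integral divided by $N$ tends to $t^{-d/2}$. Thus $m_N(t)=N^{-1}\min_{Q^N}V_{G_t}$ has limit inferior at least $u_{G_t}-\frac12t^{-d/2}$. We also have $m_N(t)\ge-t^{-d/2}$ by \eqref{eq:background}, and $m_N(t)\ge-1/2$ because $G_t$ is positive definite. The function $\min(t^{-d/2},1/2)$ is $\mu$-integrable, so Fatou's lemma applies to $m_N$ on the complement of $I$. On $I$ itself we integrate \eqref{eq:background}. Together with \eqref{eq:mellin}, these bounds give $V_v\ge Ne_0+U_w-Nu_w-o(N)$ uniformly on $Q^N$. We take $\gamma_NN$ to bound both error terms.
\end{proof}

\section{Proof of the main theorem}
\label{section:proof}

We begin with the lower bound. Constants $C$ may depend on $I$ and on any polynomials under discussion, but not on $N$, $\hbar$, or $X$. Let $\partial_k$ denote the derivative with respect to $x_k$. We view the gradient $F=\nabla U_w$ as a vector with entries $F_i\in\R^d$, and the Hessian $H=\nabla^2U_w$ as a symmetric matrix with $d\times d$ blocks
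\[
H_{ij}=-\nabla^2w(x_i-x_j)\ \text{ for $i\ne j$},\qquad H_{ii}=\sum_{j\ne i}\nabla^2w(x_i-x_j).
\]

The Hessian can be large where particles cluster, so we introduce a cutoff. Let $\omega(x)=\exp(-\sqrt{1+|x|^2})$. Then $|\nabla\omega|\le\omega$ and $\omega(x+y)\le e^{|y|}\omega(x)$, and the derivatives of $w$ up to order three are bounded by $C\omega$. Define the local densities
\[
n_i=\sum_{j=1}^N\omega(x_i-x_j)\quad\text{and}\quad n_\Lambda=\sum_{x\in\Lambda}\omega(x).
\]
Let $\chi_i$ be the value at $n_i$ of a fixed smooth function $\R\to[0,1]$ that equals $1$ on $(-\infty,n_\Lambda+2]$ and $0$ on $[n_\Lambda+3,\infty)$. We write $\chi$ for the diagonal matrix with blocks $\chi_i$ times the identity, and we set $\tH=\chi H\chi$.

Call a block matrix $K=K(X)$ \emph{tame} if
\[
\sum_j|K_{ij}|\le C,\qquad\sum_i|K_{ij}|\le C,\qquad\text{and}\qquad\sum_{i,k}|\partial_kK_{ij}|\le C
\]
for all values of the free index. Tame matrices have bounded operator norm by the Schur test, and their sums and products are tame by the Leibniz rule. The definitions give
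\begin{equation}\label{eq:basic}
|F_j|+\sum_i|H_{ij}|+\sum_{i,k}|\partial_kH_{ij}|\le Cn_j\quad\text{and}\quad\sum_k|\partial_k\chi_j|\le C.
\end{equation}
Column $j$ of $\tH$ and its derivatives vanish unless $n_j\le n_\Lambda+3$. Thus $\tH$ is tame, and so is every polynomial in $\tH$. Fix a constant $M$ that bounds the operator norms of $\tH$ and $D_w(\xi)$.

Our first lemma uses uniqueness to identify the spectrum of $\tH$. Viewing a large system from a random point is a standard device for Coulomb gases; see, for example, \cite{LS}.

\begin{lemma}\label{lemma:local}
Let $N\to\infty$ along a sequence, and let $X$ be a random element of $Q^N$ with $\E[W(X)]=o(N)$. Then the expected number of indices $i$ with $n_i>n_\Lambda+1$ is $o(N)$, and for every polynomial $g$,
\[
\frac1N\,\E\big[\tr g(\tH)\big]\to\int_\T\tr g(D_w(\xi))\,d\xi.
\]
\end{lemma}

\begin{proof}
It suffices to prove that every subsequence has a further subsequence with these properties. Let $z$ be uniform in $Q'=Q_{\sqrt L}$ and independent of $X$, and let $\eta_N=\sum_i\delta_{x_i-z}$. Then $\E[\eta_N(\Omega)]\le|\Omega|$ for all Borel sets $\Omega$. When $\Omega$ is bounded, $\E[\eta_N(\Omega)]\to|\Omega|$ and
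\begin{equation}\label{eq:moment}
\E\big[\eta_N(\Omega)^2\big]\le\frac{|\Omega|}{|Q'|}\,\E\,\#\{(i,j):|x_i-x_j|\le\operatorname{diam}\Omega\}\le C_\Omega,
\end{equation}
because $w$ is positive and $\E[U_w]=O(N)$.

The expectations of the random finite measures $\omega\eta_N$ are dominated by $\omega(x)\,dx$, so their laws are tight for the topology of weak convergence. By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and assume that $\omega\eta_N\to\omega\eta$ weakly, almost surely, for some point process $\eta$. A fixed translation changes the law of $z$ by $o(1)$ in total variation, and hence $\eta$ is stationary. By \eqref{eq:moment}, it is admissible.

Let $\varphi\ge0$ be continuous and compactly supported, with integral~$1$. For large $N$,
\[
\E\left[\iint\varphi(x)w(x-y)\,d\eta_N(x)\,d\eta_N(y)-w(0)\int\varphi\,d\eta_N\right]=\frac{2\,\E[U_w]}{|Q'|}\le2u_w+o(1).
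\]
The expression in brackets is nonnegative and converges almost surely to its analogue for $\eta$. Fatou's lemma gives $\int w\,d\alpha\le2u_w$, and so $\eta$ is almost surely a copy of $\Lambda$ by Proposition~\ref{prop:unique}.

Fix a sample for which the convergence holds and $\eta$ is a copy of $\Lambda$, and let $\cH$ be the Hessian of $w$ for the infinite configuration $\eta$. Each point $x$ of $\eta$ is the limit of exactly one particle $i(x)$ of $\eta_N$, and any fixed ball eventually contains no particles other than these. Moreover, the mass of $\omega\eta_N$ outside a large ball is uniformly small. Since $\omega(x-y)\le e^{|x|}\omega(y)$, it follows that $n_{i(x)}\to n_\Lambda$, that $\tH_{i(x)i(y)}\to\cH_{xy}$, and that the particles outside a large ball contribute uniformly little to the absolute sum of row $i(x)$ of $\tH$. The powers of $\tH$ have bounded entries, so induction on $m$ gives $(\tH^m)_{i(x)i(y)}\to(\cH^m)_{xy}$.

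Up to an isometry, $\cH$ is the convolution operator on $\Lambda$ with symbol $D_w$. The trace of each diagonal block of $g(\cH)$ is therefore $c_g=\int_\T\tr g(D_w)$. Set
\[
\beta_i=\big|\tr g(\tH)_{ii}-c_g\big|+1_{\{n_i>n_\Lambda+1\}},
\]
and let $\Omega$ be the unit ball. We have shown that the sum of $\beta_i$ over the particles of $\eta_N$ in $\Omega$ tends to zero almost surely. This sum is at most $C\eta_N(\Omega)$, so by \eqref{eq:moment} its expectation tends to zero as well. For large $N$ that expectation equals $|\Omega|\,\E[\sum_i\beta_i]/|Q'|$, which proves both assertions.
\end{proof}

For a harmonic crystal with displacement vector $y$, the force is $-Hy$ and the excess energy is $\frac12|A|^2$, where $A=H^{-1/2}Hy$. The following proposition constructs a substitute for $A$ from the forces alone, with a polynomial in place of $\lambda\mapsto\lambda^{-1/2}$.

\begin{proposition}\label{prop:newton}
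Let $\hbar\to0$ and $N\to\infty$ along a sequence, and let $X$ be a random element of $Q^N$ with $\E[W(X)]=O(\hbar N)$. Let $q$ be a real polynomial with $\lambda q(\lambda)^2\le1$ on $[-M,M]$, and set $R=\tH q(\tH)$. Then there are smooth vector fields $A\colon Q^N\to(\R^d)^N$ such that
\begin{equation}\label{eq:A1}
\tfrac12\,\E\big[|A|^2\big]\le\E[W]+o(\hbar N)
\end{equation}
and
\begin{equation}\label{eq:A2}
\E\sum_{i,k}|\partial_kA_i-R_{ik}|=o(N).
\end{equation}
\end{proposition}

\begin{proof}
Suppose $Y\in(\R^d)^N$ satisfies $|Y_i|\le1$ for all $i$, and $Y_i=0$ whenever $\chi_i=0$. Then $W(X-Y)\ge0$ by Lemma~\ref{lemma:reduction}. We apply Taylor's theorem to each pair term. The remainders add up to at most $C\sum_in_i|Y_i|^3$, and $n_i$ is bounded whenever $Y_i\ne0$. Hence
\begin{equation}\label{eq:descent}
W(X)\ge W(X)-W(X-Y)\ge\langle F,Y\rangle-\frac12\langle Y,HY\rangle-C\sum_i|Y_i|^3.
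\end{equation}

First take $Y=\tau\chi^2F$ with $\tau$ a small positive constant. The vectors $\chi_iF_i$ are bounded by \eqref{eq:basic}, so this choice is allowed, and \eqref{eq:descent} gives $W\ge\frac\tau2|\chi F|^2$. Thus
\begin{equation}\label{eq:force}
\E\big[|\chi F|^2\big]=O(\hbar N).
\end{equation}

Next we truncate the large forces. For $\delta>0$, let
\[
b(\delta)=\delta\sum_{i\,:\,|\chi_iF_i|>\delta}|\chi_iF_i|.
\]
The sum of $b(\delta)$ over all integer powers $\delta$ of $2$ is at most $2|\chi F|^2$. The number of such powers in $[\hbar^{1/3},\hbar^{1/6}]$ tends to infinity, so by \eqref{eq:force} we can choose a nonrandom $\delta$ in this interval with
\begin{equation}\label{eq:delta}
\E[b(\delta)]=o(\hbar N).
\end{equation}
Fix a smooth function $\psi\colon\R^d\to[0,1]$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$, and let $\theta(y)=\psi(y/\delta)\,y$. Then $|\theta(y)|\le\min(|y|,2\delta)$, and the derivative of $\theta$ is bounded independently of $\delta$. Define
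\[
T_i=\theta(\chi_iF_i),\qquad A=q(\tH)\,T,\qquad\text{and}\qquad Y=\chi\,q(\tH)^2\,T.
\]
The vector $Y$ is our approximate Newton step.

Since $q(\tH)^2$ is tame, every entry of $q(\tH)^2T$ has length at most $C\delta$. In particular, \eqref{eq:descent} applies to $Y$ once $\hbar$ is small. Its three terms satisfy
\begin{align*}
\langle F,Y\rangle&=|A|^2+\big\langle\chi F-T,\,q(\tH)^2T\big\rangle\ge|A|^2-Cb(\delta),\\
\langle Y,HY\rangle&=\big\langle A,\,\tH q(\tH)^2A\big\rangle\le|A|^2,\\
\sum_i|Y_i|^3&\le C\delta|Y|^2\le C\delta|\chi F|^2,
\end{align*}
where the second line uses the hypothesis on $q$. Therefore
\[
W\ge\tfrac12|A|^2-Cb(\delta)-C\delta|\chi F|^2,
\]
and \eqref{eq:A1} follows from \eqref{eq:force}, \eqref{eq:delta}, and $\delta\to0$.

To prove \eqref{eq:A2}, call an index $i$ \emph{good} if $n_i\le n_\Lambda+1$ and $|F_i|\le\delta$, and let $N_{\mathrm{bad}}$ be the number of other indices. Lemma~\ref{lemma:local} and \eqref{eq:force} give
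\[
\E[N_{\mathrm{bad}}]\le o(N)+O(\hbar N/\delta^2)=o(N).
\]
We claim that
\begin{equation}\label{eq:bad}
\sum_{i,k}|\partial_kT_i-\tH_{ik}|\le CN_{\mathrm{bad}}.
\end{equation}
By \eqref{eq:basic} and the chain rule, $\sum_k|\partial_kT_i|\le C$ for every $i$, so each bad row contributes at most $C$. If $i$ is good, then $\partial_kT_i-\tH_{ik}=(1-\chi_k)H_{ik}$. This block vanishes unless $k$ is bad, in which case it is bounded by $C\omega(x_i-x_k)$. A unit cube contains at most $C$ good particles, because each of them has $n_i\le n_\Lambda+1$. The sum of $\omega(x_i-x_k)$ over good $i$ is thus at most $C$ for each $k$, and \eqref{eq:bad} follows.

Finally, we differentiate $A=q(\tH)T$ and use the tameness of $q(\tH)$ to obtain
\[
\sum_{i,k}|\partial_kA_i-R_{ik}|\le C\sum_{j,k}|\partial_kT_j-\tH_{jk}|+C\sum_j|T_j|\le CN_{\mathrm{bad}}+C\sqrt N\,|\chi F|.
\]
The right side has expectation $o(N)$ by \eqref{eq:force}.
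\end{proof}

We now turn to the upper bound, for which we fill most of the cube with independently vibrating blocks of the lattice.

\begin{proposition}\label{prop:upper}
For every $\kappa>0$ and all sufficiently small $\hbar$,
\[
\limsup_{N\to\infty}\frac{E_N(\hbar)}N\le e_0+\hbar(e_1+2\kappa).
\]
\end{proposition}

\begin{proof}
Let $\cH$ now be the Hessian of $v$ for the infinite configuration $\Lambda$. It is a convolution operator with absolutely summable kernel and symbol $D_v\ge0$. Fix a basis of $\Lambda$, let $P$ be the set of $\ell^d$ lattice points whose coordinates lie in $\{0,\dots,\ell-1\}$, and let $\cH_P$ be the corresponding principal submatrix. Absolute summability implies that
\[
\ell^{-d}\tr g(\cH_P)\to\int_\T\tr g(D_v(\xi))\,d\xi
\]
as $\ell\to\infty$ for every polynomial $g$, and uniform approximation extends this limit to $g(\lambda)=\sqrt\lambda$. For $\varepsilon>0$, the oscillator $-\frac12\Delta+\frac12\langle y,(\cH_P+\varepsilon)y\rangle$ on $(\R^d)^P$ has a Gaussian ground state with energy $\frac12\tr\sqrt{\cH_P+\varepsilon}$. By taking $\ell$ large and $\varepsilon$ small and cutting off this Gaussian, we obtain an even, smooth, compactly supported function $\phi$ with $\|\phi\|_2=1$ and
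\begin{equation}\label{eq:block}
\frac12\int\Big(|\nabla\phi|^2+\langle y,\cH_Py\rangle|\phi|^2\Big)\,dy<\ell^d(e_1+\kappa).
\end{equation}
Constants in the rest of this proof may depend on $\ell$ and $\phi$.

The translates of $P$ by $\ell\Lambda$ partition $\Lambda$ into blocks. Retain the blocks whose Voronoi cells all lie in $[1,L-1]^d$. They contain $N-O(L^{d-1})$ sites, and at most $N$. Bring the total to $N$ by adding extra sites at distance between $1/3$ and $2/3$ from $\partial Q$ inside $Q$, separated from one another by a positive constant. Let $Z=(z_1,\dots,z_N)$ be the resulting configuration.

We first show that
\begin{equation}\label{eq:classical}
V_v(Z)\le Ne_0+o(N).
\end{equation}
For fixed $t$, we have $V_{G_t}(Z)/N\to u_{G_t}-\frac12t^{-d/2}$, because only $O(L^{d-1})$ sites are within any fixed distance of $\partial Q$. By \eqref{eq:mellin} and the reverse Fatou lemma, it suffices to bound $V_{G_t}(Z)/N$ above by a $\mu$-integrable function. For $t\ge1$, the separation of the sites gives the bound $Ct^{-d/2}$.

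For $t\le1$, write $\sum_i\delta_{z_i}-1_Q=\sigma_1+\sigma_2$, where $\sigma_1$ consists of the retained sites minus their Voronoi cells. Positive definiteness gives
\[
V_{G_t}(Z)\le\sum_{m=1}^2\iint G_t(x-y)\,d\sigma_m(x)\,d\sigma_m(y).
\]
Each cell in $\sigma_1$ is neutral, so the interaction between two cells is an average of second differences of $G_t$. Since $|\nabla^2G_t|\le CtG_{t/2}$, the term $m=1$ is at most $CNt^{1-d/2}$. The measure $\sigma_2$ lies within a bounded distance of $\partial Q$ and has bounded total variation on each unit cube. The term $m=2$ is therefore at most
\[
CL^{d-1}\min(t^{-1/2},L)^{d-1}\le CNt^{1-d/2}.
\]
The function $t^{1-d/2}$ is $\mu$-integrable on $(0,1]$ because $s>d-2$, and so \eqref{eq:classical} holds.

Write $x_i=z_i+\sqrt\hbar\,y_i$. Our trial state is the normalized product of a copy of $\phi(y)$ for each retained block and a fixed even bump function of $y_i$ for each extra site. For small $\hbar$, the particles are confined to disjoint balls in the interior of $Q$. We can therefore symmetrize or antisymmetrize without changing the energy, with all spins in the same state. In the product state the $y_i$ are bounded and have mean zero, and variables from different factors are independent.

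The kinetic energy is $\frac\hbar2\|\nabla\phi\|_2^2$ per block, plus $O(\hbar L^{d-1})$. Taylor's theorem and the summability of $|z_i-z_j|^{-s-3}$ give
\[
\E[U_v(X)]=U_v(Z)+\frac\hbar2\,\E\big\langle y,\nabla^2U_v(Z)\,y\big\rangle+O(\hbar^{3/2}N).
\]
Entries of $\nabla^2U_v(Z)$ that connect different factors do not contribute to the expectation. The submatrix for a block at distance $r$ from $\partial Q$ differs from $\cH_P$ by $O(r^{d-2-s})$, and these errors add up to $o(N)$. The extra sites contribute $O(\hbar L^{d-1})$.

It remains to consider the background potential $\Phi=v*1_Q$. Integration by parts shows that in the interior of $Q$,
\[
|\nabla^2\Phi(x)|\le C\int_{\partial Q}|x-y|^{-s-1}\,dy\le C\dist(x,\partial Q)^{d-2-s}.
\]
Hence $\E[\sum_i\Phi(x_i)]=\sum_i\Phi(z_i)+o(N)$. Combining these estimates with \eqref{eq:block} and \eqref{eq:classical} yields
\[
\limsup_{N\to\infty}E_N(\hbar)/N\le e_0+\hbar(e_1+\kappa)+C\hbar^{3/2},
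\]
which implies the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
In view of Proposition~\ref{prop:upper}, the theorem can fail only if there are $\kappa>0$ and a sequence $\hbar\to0$ such that, for each $\hbar$ in the sequence,
\[
E_N(\hbar)<N\big(e_0+\hbar(e_1-\kappa)\big)
\]
for infinitely many $N$. Suppose so, and choose $I$ with $\frac12\int_\T\tr\sqrt{D_w}>e_1-\kappa/2$. For each $\hbar$, choose such an $N$ with $N\ge1/\hbar$ and $\gamma_N\le\hbar^2$, along with a state $\Psi$ whose energy satisfies the same strict inequality. Let $X$ have probability density $|\Psi|^2$, summed over spins. By Lemma~\ref{lemma:reduction},
\begin{equation}\label{eq:assumption}
\frac{\hbar^2}2\|\nabla\Psi\|_2^2+\E[W]\le\hbar N(e_1-\kappa+2\hbar).
\end{equation}
In particular, $\E[W]=O(\hbar N)$.

Let $\varepsilon=\kappa/(2d)$. A sufficiently good uniform approximation to $(|\lambda|+\varepsilon^2/4)^{-1/2}$ gives a polynomial $q$ with
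\begin{equation}\label{eq:q}
\lambda q(\lambda)^2\le1\ \text{ on $[-M,M]$}\quad\text{and}\quad|\lambda q(\lambda)-\sqrt\lambda|\le\varepsilon\ \text{ on $[0,M]$}.
\end{equation}
Let $A$ and $R$ be as in Proposition~\ref{prop:newton}. As in the usual proof of the uncertainty principle, we expand $\|\hbar\nabla\Psi+A\Psi\|_2^2\ge0$ and integrate by parts to get
\[
\hbar^2\|\nabla\Psi\|_2^2+\E\big[|A|^2\big]\ge\hbar\,\E[\operatorname{div}A].
\]
By \eqref{eq:A1}, \eqref{eq:A2}, and Lemma~\ref{lemma:local},
\begin{align*}
\frac{\hbar^2}2\|\nabla\Psi\|_2^2+\E[W]&\ge\frac\hbar2\,\E[\tr R]-o(\hbar N)\\
&=\frac{\hbar N}2\int_\T\tr\big(D_w\,q(D_w)\big)\,d\xi-o(\hbar N)\\
&\ge\hbar N\big(e_1-3\kappa/4-o(1)\big).
\end{align*}
This inequality contradicts \eqref{eq:assumption}.
\end{proof}

\section{Extensions to related problems}
\label{section:extensions}

\subsection{Magnetic fields}

Planar Wigner crystals are often studied in a perpendicular magnetic field, which mixes the two branches of phonons \cite{Fukuyama,BM}. Let $d=2$ and $B\in\R$, and write $(a,b)^\perp=(-b,a)$. We define $E_N(\hbar,B)$ by replacing $-i\hbar\nabla_j$ with
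\[
\Pi_j=-i\hbar\nabla_j-\tfrac12Bx_j^\perp
\]
in the kinetic energy of particle $j$. There is no coupling to spin.

\begin{theorem}
Let $d=2$, $0<s<2$, and $B\in\R$. Then the conclusion of Theorem~\ref{theorem:main} holds for $E_N(\hbar,B)$, with $e_1$ replaced by
\[
e_1(B)=\frac12\int_\T\sqrt{B^2+\Big(\tr\sqrt{D_v(\xi)}\Big)^2}\,d\xi.
\]
\end{theorem}

For large $|B|$, we have
\[
e_1(B)=\frac{|B|}2+\frac1{4|B|}\int_\T\Big(\tr\sqrt{D_v}\Big)^2\,d\xi+O(|B|^{-3}).
\]
The first term is the energy of the lowest Landau level, and for $s=1$ the second is the harmonic correction used by Lam and Girvin \cite{LG} to compare the crystal with quantum Hall liquids.

\begin{proof}
Let $J$ act as $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on the coordinates of each particle. For a real matrix $R$ of the same size, define the antisymmetric matrix
\[
\cC(R)=\begin{pmatrix}BJ&-R^{\mathsf T}\\R&0\end{pmatrix},
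\]
and write $|\cC|=(\cC^{\mathsf T}\cC)^{1/2}$. When $R$ is a positive semidefinite $2\times2$ matrix, $\cC(R)$ has two double singular values $\nu_\pm$, with $\nu_+\nu_-=\det R$ and $\nu_+^2+\nu_-^2=B^2+\tr R^2$. Hence
\begin{equation}\label{eq:singular}
\tr|\cC(R)|=2\sqrt{B^2+(\tr R)^2}.
\end{equation}

For the lower bound, we argue by contradiction as in the proof of Theorem~\ref{theorem:main}. We obtain states with $\|\Pi\Psi\|_2^2+\E[W]=O(\hbar N)$, and we take $q$ as in \eqref{eq:q} for an arbitrary $\varepsilon>0$. Let $A$ and $R$ be given by Proposition~\ref{prop:newton}, and let $\Xi_1,\dots,\Xi_{4N}$ be the components of $\Pi$ followed by the operators of multiplication by the components of $A$. Their commutators are
\[
[\Xi_a,\Xi_b]=i\hbar\,\cC(\nabla A)_{ab},
\]
where $\nabla A$ is the Jacobian matrix, and $\sum_a\|\Xi_a\Psi\|_2^2=O(\hbar N)$ by \eqref{eq:A1}.

Set $\cC=\cC(R)$. Choose a polynomial $q_1$ as in \eqref{eq:q}, with $M$ replaced by a bound for the norms of $\cC^{\mathsf T}\cC$ and its lattice analogue, and let $K=\cC\,q_1(\cC^{\mathsf T}\cC)$. This matrix is real, antisymmetric, and tame when grouped into $4\times4$ blocks by particle, and it has operator norm at most~$1$. Therefore
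\begin{align*}
\sum_a\|\Xi_a\Psi\|_2^2&\ge-i\sum_{a,b}\int K_{ab}\,\overline{\Xi_a\Psi}\;\Xi_b\Psi\,dX\\
&=\frac\hbar2\,\E\big[\tr\big(K^{\mathsf T}\cC(\nabla A)\big)\big]+O(\hbar^{3/2}N).
\end{align*}
In the second line we integrated by parts and used the antisymmetry of $K$ to form commutators. The terms in which a derivative falls on $K$ are at most $C\hbar\sum_b\|\Xi_b\Psi\|_2=O(\hbar^{3/2}N)$, by tameness and the Cauchy--Schwarz inequality.

By \eqref{eq:A2}, replacing $\cC(\nabla A)$ with $\cC$ changes the expected trace by $o(N)$. What remains is the trace of a noncommutative polynomial in $\tH$ and $J$. The proof of Lemma~\ref{lemma:local} applies to such polynomials without change, because every isometric copy of the triangular lattice is a translate of a rotated copy, and rotations commute with $J$. Using \eqref{eq:A1} and \eqref{eq:q}, we find that
\[
\frac12\|\Pi\Psi\|_2^2+\E[W]\ge\frac{\hbar N}4\left(\int_\T\tr\big|\cC\big(D_w\,q(D_w)\big)\big|\,d\xi-4\varepsilon-o(1)\right).
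\]
By \eqref{eq:singular} and continuity, the coefficient of $\hbar N$ is arbitrarily close to $e_1(B)$ when $I$ is large and $\varepsilon$ is small. This gives the required contradiction.

For the upper bound, we modify the proof of Proposition~\ref{prop:upper}. The block oscillator is now half the sum of the squares of the components of $-i\nabla_j-\frac12By_j^\perp$ and $(\cH_P+\varepsilon)^{1/2}y$. These operators have commutator matrix $i\cC_P$, where $\cC_P=\cC((\cH_P+\varepsilon)^{1/2})$ is invertible. An orthogonal change of basis that puts $\cC_P$ in normal form splits the oscillator into independent one-dimensional oscillators. It therefore has an even Gaussian ground state with energy $\frac14\tr|\cC_P|$.

Approximating both square roots in $|\cC_P|$ by polynomials and using \eqref{eq:singular}, we see that $\frac14\ell^{-2}\tr|\cC_P|\to e_1(B)$ as $\ell\to\infty$ and then $\varepsilon\to0$. We cut off the ground state as before, and we multiply the trial state by $\prod_j\exp(iB\langle z_j^\perp,x_j\rangle/2\hbar)$ to center the gauge of each particle at its site. The estimates for the potential energy are unchanged.
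\end{proof}

\subsection{Dipolar gases and other short-range power laws}

When $s>d$, the potential is integrable at infinity and no background is needed. The series for $\zeta_\Lambda(s)$ then converges, and $e_0=u_v$.

\begin{theorem}
Let $d\in\{2,8,24\}$ and $s>d$, and define $E_N(\hbar)$ using $U_v$ in place of $V_v$. Then the conclusion of Theorem~\ref{theorem:main} holds.
\end{theorem}

\begin{proof}
Since $U_{G_t}\ge0$, Fatou's lemma and \eqref{eq:finiteLP} give $U_v-U_w\ge N(u_v-u_w)-o(N)$ uniformly on $Q^N$. Thus Lemma~\ref{lemma:reduction} holds with $U_v$ in place of $V_v$, and the proof of the lower bound goes through. In Proposition~\ref{prop:upper} there is no background term, and \eqref{eq:classical} is replaced by $U_v(Z)=Nu_v+o(N)$, which follows from the summability of $v$ over separated sets.
\end{proof}

For example, aligned dipoles in the plane correspond to $s=3$. With unit mass, Planck constant, and coupling, their energy per particle at density $\rho$ is
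\[
e_0\,\rho^{3/2}+e_1\,\rho^{5/4}+o(\rho^{5/4})
\]
as $\rho\to\infty$, as predicted by the harmonic theory of the dipolar crystal \cite{MPW}.

\section*{Use of artificial intelligence}

This paper was written by an AI model. The numerical values in \eqref{eq:BM} are quoted from the physics literature and play no role in the proofs.

\end{document}
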